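# A Dichotomy for Boolean PCSPs of Small Arity through Semidefinite and Affine Relaxations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify, assuming the Rich 2-to-1 Conjecture, the promise constraint satisfaction problems whose strict structure is Boolean of arity at most six and whose weak structure is an arbitrary finite structure. Each is either NP-hard or solved in polynomial time by one fixed test, the singleton version of the basic semidefinite and affine integer relaxations. The result also covers symmetric Boolean relations and delta-matroids of any arity. Unless P = NP, it follows that no level of the Sherali–Adams, Sum-of-Squares, or "LP + affine IP" hierarchies solves a template in this class that the test misses. Unconditionally, we show that the test solves every such template having block-transitive polymorphisms with arbitrarily large blocks. The proofs decompose a polymorphism into a Gaussian part and a group part, which are rounded separately.

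## 1 Introduction

Which algorithms are needed to solve all tractable constraint problems? For the constraint satisfaction problem (CSP) over a fixed finite structure, there is now a short answer. Zhuk [Zhu26] showed that a singleton combination of arc consistency and the affine integer programming hierarchy solves every template with a weak near-unanimity polymorphism.

Much less is known for *promise* CSPs [AGH17, BG21, BBKO21]. A template is a pair of finite structures $\mathbf A\to\mathbf B$. The problem $\mathrm{PCSP}(\mathbf A,\mathbf B)$ asks to distinguish instances $\mathbf X\to\mathbf A$ from instances $\mathbf X\not\to\mathbf B$. Ciardo and Živný [CŽ23a] gave a common description of five hierarchies of relaxations for these problems: bounded width, Sherali–Adams, affine integer programming (AIP), Sum-of-Squares, and BLP+AIP. Their framework describes when each level accepts. It leaves open which templates the hierarchies solve, and whether the remaining templates are hard.

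These questions are open even when $\mathbf A$ is Boolean. There is a dichotomy when both structures are Boolean and symmetric [BG21, FKOS19]. For symmetric $\mathbf A$ and larger $\mathbf B$, there are partial classifications [BBB21, NŽ24]. Another line of work restricts the shape of the polymorphisms, to monotone functions [BGS23], linear threshold functions [BK24], or unate and polynomial threshold functions [BM26]. The hardness results in [BGS23, BM26] assume the Rich 2-to-1 Conjecture of Braverman, Khot, and Minzer [BKM21].

**Contributions.** We prove a dichotomy that places no restriction on $\mathbf B$ or on the shape of the polymorphisms. It applies to the *peelable* Boolean structures of Section 3. A structure is peelable if each of its relations is of one of the following kinds:

- an arbitrary relation of arity at most six;
- a symmetric relation of any arity, possibly with some coordinates negated;
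- a delta-matroid of any arity.

The algorithm, which we call the *singleton test*, is defined in Section 2.

> **Theorem 1.** Let $(\mathbf A,\mathbf B)$ be a template with $\mathbf A$ Boolean and peelable. If the singleton test solves $\mathrm{PCSP}(\mathbf A,\mathbf B)$, the problem is in P. Otherwise, it is NP-hard, assuming the Rich 2-to-1 Conjecture.

Under this conjecture and P ≠ NP, the test therefore subsumes all five hierarchies on peelable templates (Remark 17).

Brakensiek and Guruswami [BG19, Section 8] suggested that block-transitive polymorphisms suffice for tractability. We confirm this, unconditionally, for the decision problem on peelable templates.

> **Theorem 2.** Let $\mathbf A$ be Boolean and peelable. Suppose that, for every $m$, some polymorphism of $(\mathbf A,\mathbf B)$ is invariant under a group of coordinate permutations all of whose orbits have size at least $m$. Then the singleton test solves $\mathrm{PCSP}(\mathbf A,\mathbf B)$.

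We do not obtain the full Boolean dichotomy: the method stops at arity seven (Remark 8). We also cannot remove the hypothesis of Theorem 1. The recent theorems on 4-to-1 and 2-to-1 games with perfect completeness [FMW26, OAI26] do not provide richness.

**Related techniques.** Turning a failure of a relaxation into a hardness proof is the paradigm of Raghavendra [Rag08]. Bhangale, Khot, and Minzer [BKM25] carried it over to a class of satisfiable ternary CSPs. They combine semidefinite programming with Gaussian elimination and use an invariance principle with Gaussian and group variables. Our rounding follows that idea, and our main analytic input is an inverse theorem of Bhangale, Khot, Liu, and Minzer [BKLM24]. Hardness through random 2-to-1 minors comes from [BKLM21, BGS23]. Singleton relaxations appear in [CŽ23b, Zhu25], and a combination of SDP and AIP in [CŽ24].

Our main new tool is the *frame* of a polymorphism, a choice of splitting into Gaussian and group parts. A frame may leave some coordinates influential. We show that two frames with disjoint sets of such coordinates can be spliced into a frame with none, and that such a frame rounds the relaxations exactly.

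**Organisation.** Section 2 contains definitions and the cited tools. Section 3 introduces peelable structures. Sections 4 and 5 develop the decomposition of polymorphisms, and Section 6 uses it for rounding. Section 7 studies random minors. The two theorems are proved in Section 8.

## 2 Preliminaries

### 2.1 Promise CSPs and the singleton test

Throughout, $\mathbf A$ has domain $\{0,1\}$ and $\mathbf B$ has a finite domain $B$. A *polymorphism* is a homomorphism $g:\mathbf A^n\to\mathbf B$. For $\pi:[n]\to[m]$, its *minor* $g_{/\pi}(z)=g(z\circ\pi)$ is again a polymorphism.

Let $\mathbf X$ be an instance. We may assume that every variable occurs in a constraint. For each constraint $C=(R,(x_1,\dots,x_r))$, choose a set $D_C\subseteq R^{\mathbf A}$, and consider the system
$$\sum_{a\in D_C}w_{C,a}=1,\qquad \sum_{a\in D_C}w_{C,a}\,a_j=p_{x_j}\qquad\text{for all }C,j.\tag{AIP}$$
The system (SDP) consists of these equations, the inequalities $w_{C,a}\ge0$, and a positive semidefinite matrix $M$, indexed by $X\cup\{\circ\}$, satisfying
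$$M_{\circ\circ}=1,\qquad M_{\circ x}=p_x,\qquad M_{x_jx_{j'}}=\sum_{a\in D_C}w_{C,a}\,a_ja_{j'}.\tag{SDP}$$

A solution *pins* $(C,a)$ if $w_{C,\cdot}$ is the indicator of $a$. A family $(D_C)$ of nonempty sets is *consistent* if every pair $(C,a)$ with $a\in D_C$ is pinned by an integer solution of (AIP) and by a solution of (SDP). The *singleton test* accepts $\mathbf X$ if a consistent family exists.

The test accepts whenever $\mathbf X\to\mathbf A$. It *solves* $\mathrm{PCSP}(\mathbf A,\mathbf B)$ if every accepted instance maps to $\mathbf B$. Exact semidefinite feasibility is not known to be in P, but this causes no difficulty here.

**Proposition 3.** *If the singleton test solves $\mathrm{PCSP}(\mathbf A,\mathbf B)$, the problem is in P.*

*Proof.* Let $Q$ be a set defined by rational linear constraints and a semidefinite constraint. We claim that, in polynomial time, one can either find a point of $Q$ or conclude that $Q$ contains no $0/1$ point.

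The convex hull $P$ of the $0/1$ points of $Q$ has polynomial facet complexity. Nonemptiness of such polyhedra is decidable in polynomial time from a strong separation oracle [GLS88, Theorem 6.4.1]. Run that algorithm, and stop if it queries a point of $Q$. Answer every other query with a rational hyperplane separating the point from $Q$. Such a hyperplane is given by a violated linear constraint or by symmetric Gaussian elimination. If we never stop early, the answers are valid both for $P$ and for the empty polyhedron, so $P$ is empty.

Now start from $D_C=R^{\mathbf A}$. Delete $a$ from $D_C$ if no integer solution of (AIP) pins $(C,a)$, or if the procedure above concludes that no $0/1$ solution of (SDP) does. Repeat until nothing changes. Tuples used by a homomorphism to $\mathbf A$ are never deleted. If all sets stay nonempty, they form a consistent family, and hence $\mathbf X\to\mathbf B$. ∎

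### 2.2 Rich games

A *2-to-1 game* is a bipartite multigraph with a 2-to-1 map $\pi_e:[2n]\to[n]$ on every edge. Left vertices take labels in $[2n]$ and right vertices take labels in $[n]$. An edge is satisfied if its map sends the left label to the right label. The *value* is the largest fraction of edges satisfied by a labelling. The game is *rich* if, at every left vertex, the fibres of $\pi_e$ for a random incident edge form a uniformly random pairing of $[2n]$.

**Rich 2-to-1 Conjecture** [BKM21]. *For every $\varepsilon>0$, there is $n$ for which it is NP-hard to distinguish rich 2-to-1 games of value $1$ from those of value at most $\varepsilon$.*

### 2.3 Product spaces

We write $\mu_p$ for the Bernoulli distribution of mean $p$. Degree, influence, and the truncation $u^{\le d}$ refer to the Efron–Stein decomposition; see [O'D14]. A *product function* has the form $\prod_i\varphi_i(z_i)$ with $|\varphi_i|\equiv1$.

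**Theorem 4** ([BKLM24]). *Let $\mu$ be a distribution on a finite set $\Sigma_1\times\Sigma_2\times\Sigma_3$. Suppose that the support of each two-coordinate marginal is a connected bipartite graph. For every $\varepsilon>0$, there are $d$ and $\eta>0$ with the following property, for all $n$. If $1$-bounded functions satisfy $|\mathbb E_{\mu^n}u_1u_2u_3|\ge\varepsilon$, then $|\mathbb E\,u_1LP|\ge\eta$ for some product function $P$ and some $L$ of degree at most $d$ with $\|L\|_2\le1$.*

The factors of $P$ can indeed be taken unimodular, since the correlation is affine in each of their values.

**Theorem 5** (Invariance principle [MOO10, Mos10, IM12]). *Fix a finitely supported distribution on $\mathbb R^k$. Let $Z$ be a $k\times n$ matrix with independent columns from it. Let $Y$ have independent Gaussian columns with the same mean and covariance. Take a fixed number of real multilinear polynomials, each applied to one row, of bounded degree and bounded $L^2$ norm, with all influences at most $\tau$. The expectations of any fixed bounded Lipschitz function of their values under $Z$ and $Y$ differ by $o(1)$ as $\tau\to0$, uniformly in $n$.*

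**Ultraproducts.** We pass to limits along a free ultrafilter on $\mathbb N$; see [ES12, Gol98]. An *internal* object is represented by a sequence of ordinary objects. In particular, an internal polymorphism is a sequence of polymorphisms, and its arity $n$ may be infinite. A number is *limited* if it is bounded in absolute value by an ordinary real number.

Internal probability spaces carry their Loeb measures. A bounded measurable function is almost everywhere the standard part of a bounded internal function, and we use one symbol for both. Functions in $L^2$ likewise have internal representatives with the same norm. By countable saturation, two disjoint countable sets of coordinates can be separated by an internal set. Alphabets, distributions on them, degrees, and error parameters are always ordinary.

## 3 Peelable structures

Let $R\subseteq\{0,1\}^r$. Two coordinates are *parallel* if they agree on all of $R$ or disagree on all of $R$. A nonempty relation is *reduced* if it has no constant coordinate and no two parallel coordinates. A *face* of $R$ is the set of its tuples maximising some linear function. We write $a\triangle a'$ for the set of coordinates where $a$ and $a'$ differ.

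> **Definition 6.** A relation is *peelable* if each of its reduced projections onto a nonempty set of coordinates contains tuples $a,a',c,c'$ with
> $$|(a\triangle a')\cap(c\triangle c')|=1.$$
> A Boolean structure is *peelable* if all faces of its relations are peelable.

This is a variant of Cauchy–Schwarz complexity one in the sense of Green and Tao [GT10], required of only one coordinate at a time. It is unaffected by negating coordinates.

**Proposition 7.** *All faces of a relation $R$ are peelable in each of the following cases:*

1. *$R$ has arity at most six;*
2. *$R$ is symmetric;*
3. *every edge of the polytope $\operatorname{conv}R$ joins tuples at Hamming distance at most three.*

Delta-matroids satisfy (3), as the edges of their polytopes have Hamming length at most two [BGW03].

*Proof.* It suffices to find, in each reduced projection, distinct tuples $a,a'$ such that $S=a\triangle a'$ has size at most three. Indeed, if $|S|=1$, take $c=a$ and $c'=a'$. Otherwise, no two coordinates of $S$ are parallel, so some tuple $c$ differs on $S$ from both $a$ and $a'$. Its two distances on $S$ are positive and sum to at most three, so one of them is $1$. Choose $c'\in\{a,a'\}$ accordingly.

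(1) Suppose that a reduced relation of arity $k\le6$ has $m\ge2$ tuples, at pairwise distance at least four. Summing the distances gives
$$4\binom m2\le k\lfloor m^2/4\rfloor,$$
so $m\le4$. The coordinates induce distinct nontrivial bipartitions of the tuples. If $m\le3$, this gives $k\le3$, which is impossible. If $m=4$, the inequality forces six balanced bipartitions, but there are only three.

(2) Let the face maximise $\sum_i\omega_ia_i$, and let its projection onto $T$ be reduced. Suppose that some tuple has $a_i\ne a_j$, where $i\in T$ and $\omega_i=\omega_j$. Swapping these entries gives a pair at projected distance one or two. Otherwise, $\omega$ is injective on $T$. Since $\omega_i>\omega_j$ implies $a_i\ge a_j$ on the face, the projected tuples have the form $1\cdots10\cdots0$. Reducedness forces all these patterns to occur, and two of them are at distance one.

(3) The graph of a face is connected, so every nonconstant coordinate changes along some edge. ∎

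**Remark 8.** The simplex code of length seven is reduced and is not peelable: the supports of two nonzero codewords meet in two or four positions. Correlations on this relation detect quadratic phases, which Theorem 4 does not describe. Treating all Boolean relations by our method would require higher-order inverse theorems; see [Min26].

## 4 Structured functions

### 4.1 Stable functions and frequencies

Consider an internal product space $(\Sigma^n,\mu^n)$ with $\mu$ of full support. A *polynomial* is an internal function of ordinary finite degree and limited $L^2$ norm. By hypercontractivity, all its moments are limited. A function is *stable* if it is an $L^2$ limit of polynomials. We use three elementary facts.

**(S1)** Let $(Z,Z')$ have i.i.d. coordinate pairs, each having both marginals $\mu$ and unequal entries with probability at most $\varepsilon$. If $S$ is stable, then $\|S(Z)-S(Z')\|_2\to0$ as $\varepsilon\to0$.

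Indeed, the associated Markov operator preserves Efron–Stein components and is within $O_\mu(d\varepsilon)$ of the identity in degree at most $d$. Conversely, this property for independent resampling forces the weight above degree $d$ to tend to zero. Thus it characterises stability.

**(S2)** A Lipschitz function of finitely many stable functions is stable, by (S1). Hence bounded stable functions form an algebra, dense among the stable functions.

**(S3)** A product function is stable if $\sum_i\operatorname{Var}\varphi_i$ is limited. Otherwise, it is orthogonal to all stable functions. This holds because its weights by degree are the distribution of a sum of independent Bernoulli variables with means $\operatorname{Var}\varphi_i$.

Now take $\mu=\mu_p$ with $0<p<1$. Let $\mathbb G$ be the group of internal *frequencies* $\alpha\in(\mathbb R/\mathbb Z)^n$. Put
$$e_\alpha(z)=\exp\Big(2\pi\mathrm i\sum_i\alpha_iz_i\Big),\qquad |\alpha|^2=\sum_i\|\alpha_i\|^2,\qquad \mathbb G_0=\{\alpha:|\alpha|\text{ is limited}\},$$
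where $\|\cdot\|$ is distance to the nearest integer. By (S3), $e_\alpha$ is stable for $\alpha\in\mathbb G_0$ and orthogonal to stable functions otherwise.

A function is *structured* if it lies in the closed span of the functions $Se_\alpha$ with $S$ bounded and stable. This span is an algebra closed under conjugation. Therefore, the orthogonal projection $u\mapsto u^\sharp$ onto its closure is a conditional expectation.

Let $\widehat u(\alpha)$ be the projection of $ue_{-\alpha}$ onto the stable functions. By (S2) and (S3),
$$u^\sharp=\sum_{\alpha\in\mathbb G/\mathbb G_0}\widehat u(\alpha)e_\alpha,\qquad \widehat u(\alpha+\beta)=\widehat u(\alpha)e_{-\beta}\quad(\beta\in\mathbb G_0).\tag{1}$$
The sum is orthogonal, and its terms do not depend on the chosen representatives.

### 4.2 A counting lemma

Fix $0<\delta<1/2$. Put each coordinate independently in $U$ with probability $\delta$, in $V$ with probability $\delta$, and in neither set otherwise. Sample independent $\mu_p$-strings $s,s'$ on $U$, strings $t,t'$ on $V$, and a string $o$ elsewhere. Define
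$$\|u\|_\delta^4=\mathbb E\;u(s,t,o)\,\overline{u(s',t,o)}\,\overline{u(s,t',o)}\,u(s',t',o).$$
For fixed $U,V,o$, this is the fourth power of the box norm of $u(\cdot,\cdot,o)$. The box norm bounds the correlation with any $1$-bounded product $\varphi(s)\psi(t)$.

**Lemma 9.** *For bounded real $u$ and any $\delta\in(0,1/2)$, we have $u^\sharp=0$ if and only if $\|u\|_\delta=0$.*

*Proof.* Suppose $\|u\|_\delta>0$. Regard the defining expression as a correlation of three functions, with arguments $(s,t,o)$, $(s',t',o)$, and the pair of the other two strings. The support in one coordinate is
$$\{(x,y,(x',y'))\in\{0,1\}^4:x+y=x'+y'\}.$$
Its three pairwise projections are connected. Theorem 4 gives $u^\sharp\ne0$.

Suppose $\|u\|_\delta=0$. Then $v=ue_{-\alpha}$ also satisfies $\|v\|_\delta=0$, for every $\alpha$. Hence
$$(1-2\delta)^d\|v^{\le d}\|_2^2\le\mathbb E_{U,V,o}\big|\mathbb E_{s,t}\,v(s,t,o)\big|^2=0$$
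for every $d$. Thus $\widehat u(\alpha)=0$. ∎

For a matrix $Z$ whose columns lie in a relation $F\subseteq\{0,1\}^k$, let $Z_v$ denote its $v$-th row.

**Proposition 10.** *Let $F$ be reduced and peelable, let $\nu$ have support $F$, and let $Z\sim\nu^n$. For bounded real functions $u_1,\dots,u_k$,*
$$\mathbb E\prod_vu_v(Z_v)=\mathbb E\prod_vu_v^\sharp(Z_v),$$
*where $u_v^\sharp$ is taken with respect to the $v$-th marginal.*

*Proof.* We replace the functions one at a time. Let $T$ be the set of coordinates not yet treated. Peelability gives $v\in T$ and $a,a',c,c'\in F$ such that
$$T\cap(a\triangle a')\cap(c\triangle c')=\{v\}.$$
The product of the functions already replaced is a limit of sums of terms $SP$, where $S$ is bounded and stable on $F^n$ and $P$ is a product function. Writing $u=u_v-u_v^\sharp$, it suffices to prove that
$$\mathbb E\Big[S(Z)P(Z)\,u(Z_v)\prod_{v'\in T\setminus\{v\}}u_{v'}(Z_{v'})\Big]=0.\tag{2}$$

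Let $\nu_1$ and $\nu_2$ be the distributions on $\{a,a'\}$ and $\{c,c'\}$ having the same $v$-th marginal as $\nu$. For small $\delta$, write
$$\nu=(1-2\delta)\nu_0+\delta\nu_1+\delta\nu_2.$$
The distribution $\nu_0$ has that marginal too. Let $U$ and $V$ be the sets of columns sampled from $\nu_1$ and $\nu_2$. Condition on $U$, $V$, and all other columns. By (S1), replacing $S$ by its conditional expectation changes (2) by $o(1)$ as $\delta\to0$.

The columns in $U$ and $V$ are determined by their $v$-th entries, which form strings $s$ and $t$. Each row $Z_{v'}$ with $v'\in T\setminus\{v\}$ depends on at most one of these strings, and $P$ factors between them. The conditional expectation is therefore a correlation of $u(s,t,o)$ with a bounded product $\varphi(s)\psi(t)$. Its average is $O(\|u\|_\delta)$, which is zero by Lemma 9. Letting $\delta\to0$ proves (2). ∎

## 5 Frames

Fix a finite set $\mathcal P\subseteq(0,1)$. For $g:\{0,1\}^n\to B$ and $b\in B^2$, let $g_b$ be the indicator of
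$$\{z:(g(z),g(\mathbf1-z))=b\}.$$
We write $g_{p,b}$ when this function is considered under $\mu_p^n$, where $p\in\mathcal P$. A measurable function *ignores* coordinate $i$ if flipping $z_i$ leaves it unchanged almost everywhere.

> **Definition 11.** A *frame* of an internal function $g$ is a countable subgroup $\Lambda\le\mathbb G$ such that $\Lambda\cap\mathbb G_0=\{0\}$ and
> $$g_{p,b}^\sharp=\sum_{\lambda\in\Lambda}\widehat{g_{p,b}}(\lambda)e_\lambda\qquad\text{for all }p\in\mathcal P,\ b\in B^2.$$
> It *exposes* coordinate $i$ if one of these coefficients does not ignore $i$. It is *smooth* if it exposes no coordinate.

A stable function ignores $i$ exactly when all its truncations have infinitesimal influence at $i$. A polynomial has limited total influence, so a frame exposes only countably many coordinates.

**Lemma 12.** *If two frames of $g$ expose disjoint sets, then $g$ has a smooth frame.*

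*Proof.* Let $\Lambda_1,\Lambda_2$ expose $J_1,J_2$. Choose an internal set $T\supseteq J_1$ disjoint from $J_2$. For $\lambda\in\Lambda_1\cap(\Lambda_2+\mathbb G_0)$, let $\lambda'$ be the unique element of $\Lambda_2$ congruent to $\lambda$ modulo $\mathbb G_0$. Let $\lambda''$ agree with $\lambda'$ on $T$ and with $\lambda$ elsewhere.

The map $\lambda\mapsto\lambda''$ is a homomorphism, and $\lambda''-\lambda\in\mathbb G_0$. Every class contributing to (1) meets both frames. Thus the image of this map is a frame. For $u=g_{p,b}$, equation (1) gives
$$\widehat u(\lambda'')=\widehat u(\lambda)e_{\lambda-\lambda''}=\widehat u(\lambda')e_{\lambda'-\lambda''}.$$
The middle expression ignores every coordinate outside $T$, and the last ignores every coordinate in $T$. ∎

To construct frames, we use a more flexible notion. A *cover* of $g$ is a pair $(\Xi,J)$, consisting of a countable subgroup $\Xi\le\mathbb G$ and a set $J$ of coordinates, such that:

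- **(C1)** If $\alpha\in\Xi\cap\mathbb G_0$ and $i\notin J$, then $\|\alpha_i\|$ is infinitesimal.
- **(C2)** Each $g_{p,b}^\sharp$ is measurable with respect to the characters $e_\alpha$, $\alpha\in\Xi$, and the stable functions ignoring every coordinate outside $J$.

**Lemma 13.** *If $(\Xi,J)$ is a cover of $g$, some frame of $g$ exposes only coordinates in $J$.*

*Proof.* Let $\mathbb G_J$ consist of the elements of $\mathbb G_0$ that are infinitesimal at every coordinate outside $J$. This group is divisible, as one sees by dividing representatives in $(-1/2,1/2]$. Hence
$$\Xi+\mathbb G_J=\mathbb G_J\oplus\Lambda$$
for a countable subgroup $\Lambda$. By (C1), $\Lambda\cap\mathbb G_0=\{0\}$.

For $\beta\in\mathbb G_J$, the character $e_\beta$ is stable and ignores every coordinate outside $J$. By (C2), each $g_{p,b}^\sharp$ is therefore an $L^2$ limit of finite sums $\sum_{\lambda\in\Lambda}S_\lambda e_\lambda$, where the $S_\lambda$ are stable and ignore those coordinates. Orthogonality implies that the coefficients converge, and their limits ignore the same coordinates. ∎

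For the reduction, the relevant coordinates must be selected from ordinary polymorphisms.

**Lemma 14.** *One can assign to every ordinary function $g:\{0,1\}^n\to B$ a sequence of coordinates $\ell_1(g),\ell_2(g),\dots$ with the following property. Every internal $g$ has a cover $(\Xi,J(g))$ with $\frac12\mathbf1\in\Xi$, where*
$$J(g)=\{\ell_t(g):t\in\mathbb N\}.$$

*Proof.* For $p\in\mathcal P$, $b\in B^2$, and $d\in\mathbb N$, call $\alpha$ *heavy* if
$$\|(g_{p,b}e_{-\alpha})^{\le d}\|_2\ge1/d.$$
Choose $d^2$ frequencies minimising the largest distance from a heavy frequency to its nearest chosen one. If there are no heavy frequencies, choose arbitrarily.

Consider all formal integer combinations $\alpha$ of the chosen frequencies and $\frac12\mathbf1$. For each combination, rank the coordinates by decreasing $\|\alpha_i\|$. For each combination and each $(p,b,d)$, also rank them by decreasing influence on $(g_{p,b}e_{-\alpha})^{\le d}$. Pad the rankings by repetition. They are indexed by a countable set independent of $g$. Merge them into one sequence using a fixed enumeration of pairs (ranking, position).

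Now let $g$ be internal, and let $\Xi$ consist of the values of these countably many combinations. By (1), the heavy frequencies for $(p,b,d)$ lie in at most $d^2$ classes modulo $\mathbb G_0$. Choosing one from each class makes every relevant distance limited. An internal set of limited numbers has a limited bound, so the minimised distance is limited too. Every $\alpha$ with $\widehat{g_{p,b}}(\alpha)\ne0$ is heavy for some $d$. Hence its class meets $\Xi$.

A nonnegative vector with limited sum has all its non-infinitesimal entries at finite ranks. Applying this to $(\|\alpha_i\|^2)_i$ proves (C1). Applying it to the influences shows that $\widehat{g_{p,b}}(\alpha)$ ignores every coordinate outside $J(g)$, for all $\alpha\in\Xi$. Now (1) gives (C2). ∎

## 6 Rounding with a smooth frame

Let $(D_C)$ be a consistent family for $\mathbf X$. Average one pinning solution of (SDP) for each $(C,a)$. This gives a solution $(w,p,M)$ in which $w_C$ is a distribution with support exactly $D_C$. Set
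$$\mathcal P=\{p_x:0<p_x<1\}.\tag{3}$$

> **Proposition 15.** Let $\mathbf A$ be peelable. If an internal polymorphism $g$ has a smooth frame with respect to (3), then $\mathbf X\to\mathbf B$.

*Proof.* Let $\Lambda$ be the smooth frame.

**Parallel variables.** A variable with $p_x\in\{0,1\}$ receives the colour $g(p_x,\dots,p_x)$. Join two of the remaining variables if they occupy parallel coordinates of some $D_C$, and choose a representative of each connected component.

Following the joins expresses each variable as its representative or as the negation of its representative. This expression is unambiguous, since otherwise (AIP) would imply $2p_x=1$, contradicting integer solvability. We shall choose a pair $b_x\in B^2$ for each representative $x$. Variables equal to $x$ receive the first component, and variables opposite to $x$ receive the second.

**The two parts of the polymorphism.** Let $K=\operatorname{Hom}(\Lambda,\mathbb R/\mathbb Z)$, a compact metrisable group. Define $h:\{0,1\}^n\to K$ by letting $h(z)(\lambda)$ be the standard part of $\sum_i\lambda_iz_i$. Put $k_*=h(\mathbf1)$.

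For $p\in\mathcal P$, let $\Gamma_p$ list the real and imaginary parts of all truncations of the coefficients $\widehat{g_{p,b}}(\lambda)$, $\lambda\in\Lambda$. These are countably many polynomials. Since the frame is smooth, each has infinitesimal maximum influence. There are Borel functions $\Phi_{p,b}:\mathbb R^{\mathbb N}\times K\to[0,1]$ such that
$$g_{p,b}^\sharp(z)=\Phi_{p,b}(\Gamma_p(z),h(z))\quad\text{almost everywhere},\qquad\sum_b\Phi_{p,b}=1.\tag{4}$$

**Sampling.** Take an internal matrix $Y$, with rows indexed by $X$, whose $n$ columns are independent Gaussians with mean $(p_x)$ and covariance $(M_{xx'}-p_xp_{x'})$. For a representative $x$, let $\gamma_x$ be the standard part of $\Gamma_{p_x}(Y_x)$, evaluating the polynomials multilinearly.

Let $(w^0,p^0),\dots,(w^m,p^m)$ be integer solutions of (AIP) pinning all pairs $(C,a)$. Independently of $Y$, choose independent Haar elements $k_1,\dots,k_m\in K$. Put
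$$k_0=k_*-\sum_{j\ge1}k_j,\qquad y_x=\sum_{j=0}^mp_x^jk_j.$$
For a representative $x$, both $0$ and $1$ occur among the $p_x^j$. Thus the differences $p_x^j-p_x^0$ generate $\mathbb Z$, and $y_x$ is Haar distributed.

Choose $b_x$ with $\Phi_{p_x,b_x}(\gamma_x,y_x)>0$. We show that each constraint is satisfied almost surely.

**Normalising a constraint.** Fix $C$, with relation symbol $R$. Take the face of $R^{\mathbf A}$ whose convex hull contains the mean of $w_C$ in its relative interior. It contains $D_C$ and carries a distribution of full support with the same mean. Its constant coordinates are exactly those with $p_x\in\{0,1\}$.

Negate the coordinates whose variables are opposite to their representatives. Coordinates parallel on the face are parallel on $D_C$, so nonconstant ones now agree and have the same representative. Delete constant and duplicate coordinates. This gives a reduced peelable relation $F\subseteq\{0,1\}^k$, whose coordinate $v$ corresponds to a representative $x(v)$. If $k=0$, the constraint is satisfied, so assume $k\ge1$.

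Let $\sigma$ be the image of $w_C$ on $F$. Let $\nu$ have full support on $F$ and the same mean as $\sigma$. Fix pairs $(b_v)_{v\in[k]}$ that, under the colouring rule above, would violate $C$. Abbreviate $\Phi_v=\Phi_{p_{x(v)},b_v}$ and $\Gamma_v=\Gamma_{p_{x(v)}}$. It suffices to prove
$$\mathbb E\prod_v\Phi_v(\gamma_{x(v)},y_{x(v)})=0.\tag{5}$$

**Equidistribution.** Let $Z$ have independent columns from $(1-\varepsilon)\sigma+\varepsilon\nu$. As $g$ is a polymorphism, $\prod_vg_{b_v}(Z_v)$ is identically zero. Proposition 10 and (4) yield
$$\mathbb E\prod_v\Phi_v(\Gamma_v(Z_v),h(Z_v))=0.\tag{6}$$

The tuple $(h(Z_v))_v$ belongs to
$$H=\Big\{\Big(\sum_{a\in F}a_vk_a\Big)_v:\ k_a\in K,\ \sum_{a\in F}k_a=k_*\Big\}.$$
This is a coset of the closed subgroup $H_0$ obtained by replacing $k_*$ by $0$. A character $(\lambda_v)\in\Lambda^k$ is nontrivial on $H_0$ precisely when
$$\sum_v(a_v-a'_v)\lambda_v\ne0\qquad\text{for some }a,a'\in F.$$
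Such an element of $\Lambda$ lies outside $\mathbb G_0$. The factors of the product function $\prod_ve_{\lambda_v}(Z_v)$ then have unlimited total variance. By (S3), this function is orthogonal to all stable functions of $Z$.

Consequently, $(h(Z_v))_v$ is uniform on $H$ and independent of $(\Gamma_v(Z_v))_v$. Equation (6) becomes
$$\mathbb E\int_H\prod_v\Phi_v(\Gamma_v(Z_v),q_v)\,dq=0.\tag{7}$$

**Passing to the relaxations.** Couple $Z$ with $Z^0\sim\sigma^n$ so that corresponding columns differ with probability at most $\varepsilon$. The rows $Z_v$ and $Z_v^0$ have the same distribution. Approximate each $\Phi_v$ in $L^1$ by bounded Lipschitz functions of finitely many arguments, and apply (S1). Letting $\varepsilon\to0$ proves (7) for $Z^0$.

The columns of $(Y_{x(v)})_v$ have the same mean and covariance as $\sigma$. By Theorem 5, $(\Gamma_v(Z_v^0))_v$ and $(\gamma_{x(v)})_v$ have the same distribution. Hence
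$$\mathbb E\int_H\prod_v\Phi_v(\gamma_{x(v)},q_v)\,dq=0.\tag{8}$$

Each $(p^j_{x(v)})_v$ is an integer affine combination of tuples of $F$. Thus $(y_{x(v)})_v\in H$, although it need not be uniform. Add an independent element $\eta$, uniform on an open neighbourhood of zero in $H_0$. The sum has a density on $H$, so (8) gives
$$\mathbb E\prod_v\Phi_v(\gamma_{x(v)},y_{x(v)}+\eta_v)=0.$$
Each $y_{x(v)}$ is Haar distributed and independent of $\gamma_{x(v)}$. Translation is continuous in $L^1$, so shrinking the neighbourhood proves (5). ∎

## 7 Random minors

In this section, $\pi:[2n]\to[n]$ is obtained from a uniformly random pairing of $[2n]$, with the pairs numbered by any fixed internal rule. For a frequency $\alpha$, put
$$(\pi_*\alpha)_j=\sum_{\pi(i)=j}\alpha_i.$$

> **Proposition 16.** Let $f$ be internal of infinite arity $2n$, with a cover $(\Xi,J)$ such that $\frac12\mathbf1\in\Xi$. For almost every $\pi$, the pair $(\pi_*\Xi,\pi(J))$ is a cover of $f_{/\pi}$.

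We first establish two estimates for ordinary $n$. The second uses Gowers' multiplicity argument for quasirandom groups [Gow08].

**(R1)** *For a distribution $\mu$ on a finite set and $z\sim\mu^n$, the density $\rho$ of $z\circ\pi$ with respect to $\mu^{2n}$ satisfies $\mathbb E\rho^{3/2}=O_\mu(1)$.*

Let $P_n(k)$ be the multinomial probability of a count vector $k$. On strings with counts $2k$, we have $\rho=P_n(k)/P_{2n}(2k)$; elsewhere $\rho=0$. Write $D$ for the relative entropy of $k/n$ from $\mu$, and put $W(k)=\sqrt{n+1}\big/\prod_s\sqrt{k_s+1}$. Stirling's formula gives
$$P_n(k)\asymp W(k)e^{-nD},\qquad P_{2n}(2k)\asymp W(k)e^{-2nD}.$$
Hence $\mathbb E\rho^{3/2}=O\big(\sum_kW(k)e^{-nD/2}\big)$. By Pinsker's inequality, the terms near $n\mu$ are dominated by a normalised Gaussian sum, and the others are exponentially small. This proves (R1). In particular, truncating $\rho$ at height $N$ changes it by $O(N^{-1/2})$ in $L^1$.

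**(R2)** *Uniformly over $\varphi:\{0,1\}^{2n}\to[-1,1]$,*
$$\operatorname{Var}_\pi\,\mathbb E_{z\sim\mu_p^n}\varphi(z\circ\pi)\longrightarrow0\qquad(n\to\infty).$$

Subtracting the average of $\varphi$ under $S_{2n}$ does not change the variance. Call the result $\varphi_1$. The variance is at most $\langle\varphi_1,T\varphi_1\rangle$, where the kernel of $T$ is the density of $(z\circ\pi,z'\circ\pi)$ for independent $z,z'$.

By (R1) for the alphabet $\{0,1\}^2$, truncating this kernel at $N$ costs $O(N^{-1/2})$. The truncated operator is self-adjoint, commutes with $S_{2n}$, and has Hilbert–Schmidt norm at most $N$. For $n\ge3$, the sign representation does not occur on $\{0,1\}^{2n}$, and every other nontrivial irreducible representation has dimension at least $2n-1$. Thus the operator has norm at most $N/\sqrt{2n-1}$ on the complement of the invariant functions. Letting $n$ and then $N$ tend to infinity proves (R2).

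*Proof of Proposition 16.* We verify countably many almost-sure statements.

**Frequencies.** Fix $\alpha\in\Xi$. If $\alpha$ or $\alpha+\frac12\mathbf1$ lies in $\mathbb G_0$, that frequency is infinitesimal outside $J$. Since $\pi_*(\frac12\mathbf1)=0$, the frequency $\pi_*\alpha$ is infinitesimal outside $\pi(J)$.

Otherwise, we claim that $Q=|\pi_*\alpha|^2$ has unlimited expectation. Averaging the identity
$$2\alpha_i=(\alpha_i+\alpha_j)+(\alpha_i+\alpha_l)-(\alpha_j+\alpha_l)$$
over distinct $i,j,l$ gives $|2\alpha|^2\le18\,\mathbb EQ$. If $\mathbb EQ$ were limited, we could write $\alpha=\beta+\frac12\mathbf1_T$ with $\beta\in\mathbb G_0$. Then
$$\mathbb E\big|\pi_*(\tfrac12\mathbf1_T)\big|^2=\frac{|T|(2n-|T|)}{4(2n-1)}$$
would be limited. So $T$ or its complement would have limited size, a contradiction.

Two given disjoint pairs occur in the pairing with probability $1/((2n-1)(2n-3))$. Therefore,
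$$\mathbb EQ^2\le\tfrac14\mathbb EQ+\tfrac{2n-1}{2n-3}(\mathbb EQ)^2.$$
By Chebyshev's inequality, $Q$ is almost surely unlimited. This proves (C1).

**The unstructured part.** Fix $p,b$, and choose an internal representative $r$ of $f_{p,b}^\sharp$ with values in $[0,1]$. Put $u=f_{p,b}-r$ and $\delta=1/4$. Lemma 9 gives $\|u\|_\delta=0$. We claim that
$$\mathbb E_\pi\|u_{/\pi}\|_\delta^4=0.\tag{9}$$

Pull the data $(U,V,o)$ defining the norm back to $[2n]$. Conditional on these data, the pairings of $U$ and $V$ are independent and uniform. Both sets are almost surely infinite. Applying (R2) on $U$ and then on $V$ lets us use independent pairings for all four strings $s,s',t,t'$.

The resulting expression is the expectation defining $\|u\|_\delta^4$, weighted by
$$\rho_0(U,V,o)\,\rho_U(s)\rho_U(s')\,\rho_V(t)\rho_V(t').$$
Each factor is a density as in (R1); the first is for a four-letter alphabet. Truncating these densities at $N$ costs $O(N^{-1/2})$. The box norm is a Schatten norm, so multiplying by a function of $s$ or of $t$ bounded by $N$ increases it by a factor of at most $N$. The left-hand side of (9) is therefore at most
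$$N^9\|u\|_\delta^4+O(N^{-1/2}).$$
This proves (9). By Lemma 9, $(u_{/\pi})^\sharp=0$ almost surely.

**Polynomials.** Let $L$ be a polynomial whose influences outside $J$ are infinitesimal. By (R1), Hölder's inequality, and hypercontractivity, $L_{/\pi}$ almost surely has limited norm. We show that it almost surely ignores every coordinate outside $\pi(J)$.

For $\tau>0$, let $J_\tau=\{i:\operatorname{Inf}_i(L)\ge\tau\}\subseteq J$. Write $\partial_i$ for the discrete derivative. Changing the two coordinates of a pair one at a time gives
$$\mathbb E_z|\partial_jL_{/\pi}(z)|^4=O\Big(\sum_{\pi(i)=j}\mathbb E_z|\partial_iL(z\circ\pi)|^4\Big).$$
Using (R1), Hölder's inequality, and hypercontractivity again,
$$\mathbb E_\pi\sum_{j\notin\pi(J_\tau)}\|\partial_jL_{/\pi}\|_4^4
=O\Big(\sum_{i\notin J_\tau}\|\partial_iL\|_{12}^4\Big)
=O\Big(\sum_{i\notin J_\tau}\operatorname{Inf}_i(L)^2\Big)=O(\tau).$$
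Markov's inequality and the Borel–Cantelli lemma, with $\tau=4^{-m}$, prove the assertion.

**The structured part.** A stable function ignoring the coordinates outside $J$ is the limit of its truncations, which are polynomials of the kind just considered. By (C2), we can therefore find bounded Lipschitz functions $r_m$ of finitely many such polynomials and characters from $\Xi$, with $\|r-r_m\|_3\le2^{-m}$. By (R1),
$$\mathbb E_\pi\|r_{/\pi}-(r_m)_{/\pi}\|_1=O(2^{-m}).$$
Thus $(r_m)_{/\pi}\to r_{/\pi}$ in $L^1$ almost surely.

It follows that $r_{/\pi}$ is measurable with respect to characters from $\pi_*\Xi$ and stable functions ignoring the coordinates outside $\pi(J)$. In particular, it is structured. Since $(u_{/\pi})^\sharp=0$, we have $r_{/\pi}=(f_{/\pi})_{p,b}^\sharp$. This proves (C2). ∎

## 8 Proofs of Theorems 1 and 2

*Proof of Theorem 2.* Let the test accept $\mathbf X$, and define $\mathcal P$ by (3). The hypothesis gives an internal polymorphism $g$ invariant under an internal group whose orbits are all infinite. By Lemmas 13 and 14, it has a frame. Let $J$ be the countable set that this frame exposes.

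A uniformly random group element $\theta$ sends any given coordinate to any other given coordinate with probability zero, and also fixes it with probability zero. Hence $\theta(J)\cap J=\emptyset$ almost surely. Permuting the frame by $\theta$ gives a frame of $g$ exposing $\theta(J)$. Lemma 12 provides a smooth frame, and Proposition 15 yields $\mathbf X\to\mathbf B$. ∎

*Proof of Theorem 1.* The first assertion is Proposition 3. For the second, fix an accepted instance $\mathbf X\not\to\mathbf B$. Define $\mathcal P$ by (3), and take the lists of Lemma 14. By Proposition 15, no internal polymorphism has a smooth frame. Write
$$I_N(g)=\{\ell_1(g),\dots,\ell_N(g)\}.$$

We claim that there is $N\in\mathbb N$ with the following property. For every polymorphism $f$ of arity $2n\ge2N$, at least half of the pairings of $[2n]$ satisfy
$$\pi(I_N(f))\cap I_N(f_{/\pi})\ne\emptyset\tag{10}$$
for every map $\pi:[2n]\to[n]$ having that pairing as its fibres.

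Suppose not. For each $N$, choose a counterexample, and number each bad pairing so that (10) fails. In the ultraproduct, we obtain a polymorphism $f$ of infinite arity such that
$$\pi(J(f))\cap J(f_{/\pi})=\emptyset$$
on a set of pairings of measure at least $1/2$. Choose one of these for which Proposition 16 holds. Then $f_{/\pi}$ has a cover with coordinate set $\pi(J(f))$. By Lemma 14, it has another with coordinate set $J(f_{/\pi})$. Lemmas 13 and 12 give a smooth frame, a contradiction. This proves the claim.

We now apply the standard long-code reduction [BBKO21]. Given a rich game, take a copy of $\mathbf A^{2n}$ for each left vertex and a copy of $\mathbf A^n$ for each right vertex. For every edge $e=uv$, identify the point $z$ in the copy of $v$ with $z\circ\pi_e$ in the copy of $u$. For fixed $n$, the resulting instance is constructed in polynomial time.

A satisfying labelling gives a homomorphism to $\mathbf A$ by evaluation at the labels. Conversely, a homomorphism to $\mathbf B$ gives polymorphisms $f_u$ and $g_v$ with $g_v=(f_u)_{/\pi_e}$ on every edge. If $n\ge N$, choose labels independently and uniformly from $I_N(f_u)$ and $I_N(g_v)$. Richness and (10) show that the expected satisfied fraction is at least $1/(2N^2)$. If $n<N$, a uniformly random labelling already achieves this bound.

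Thus games of value at most $1/(3N^2)$ produce instances with no homomorphism to $\mathbf B$. The Rich 2-to-1 Conjecture now gives NP-hardness. ∎

**Remark 17.** The ellipsoid argument in Proposition 3 also applies to the Gram-matrix formulation of any fixed Sum-of-Squares level. A template solved by any of the five hierarchies of [CŽ23a] is therefore in P. If it is peelable, then the singleton test solves it, assuming the Rich 2-to-1 Conjecture and P ≠ NP.
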